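\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Sp}{\mathbb{S}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\mes}{mes}

\begin{document}
\title[Global attractor for the quintic wave equation]{Global attractor and exponential stabilization for the quintic wave equation with localized damping on compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B41, 35L71, 35B60, 93D23}
\keywords{energy-critical wave equation, global attractor, geometric control, unique continuation}

\begin{abstract}
We study the defocusing energy-critical wave equation on a closed three-dimensional manifold, damped in a region that satisfies the geometric control condition. We prove unique continuation from this region. On the round sphere, on every locally homogeneous manifold, and for a generic metric on any manifold, we show that the semigroup has a finite-dimensional global attractor and that solutions of the unforced quintic Klein--Gordon equation decay exponentially, whatever their size. For the remaining metrics we obtain the same conclusions under an additional condition on focal points.
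\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long-time dynamics of the wave equation with localized damping and critical nonlinearity
\begin{equation}
u_{tt}-\Delta u+\alpha(x)u_t+\lambda u+f(u)=h(x),\qquad (t,x)\in(0,\infty)\times M, \tag{1.1}
\end{equation}
where $M$ is a compact three-dimensional Riemannian manifold without boundary and $f(u)=u^5+\text{lower order terms}$.

For the linear equation, exponential decay is equivalent to the geometric control condition, which asks that every geodesic enter the set $\{\alpha>0\}$ (see [3], [21]). A basic question is whether the same condition governs the nonlinear equation. For nonlinearities of subquintic growth, Dehman, Lebeau and Zuazua [8] reduced this question to a unique continuation property. Joly and Laurent [13] proved that property for analytic $f$, using ideas of Hale and Raugel [11], and obtained exponential stabilization and global attractors. Laurent and Loyola [18] proved unique continuation in finite time, again in the subcritical case (see also their survey [19]).

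Less is known for the quintic nonlinearity. In bounded domains, we refer to [14] for attractors with constant damping, and to [5] and [4] for decay with locally distributed frictional damping and with Kelvin--Voigt damping. The closest work is that of Laurent [17], which builds on [2], [7] and [12]. He proved exponential decay for (1.1) with $f(u)=u^5$ and $h=0$ under two restrictions. First, the data must be small in $L^2\times H^{-1}$, because unique continuation was not available for the critical equation. Second, geometric control must hold in a time shorter than the first time $T_{\rm foc}$ at which a positive measure of geodesics issued from one point meet again. This excludes, for example, a thin neighbourhood of the half-equator $\{x_4=0,\ x_3\geq0\}$ in the sphere $\Sp^3$, although every great circle meets it. Both the unique continuation and the decay in this example are left open in [17]. In the present paper we settle these two problems affirmatively.

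The obstacle is that $u\mapsto u^5$ is not compact. A solution may concentrate at a point, where the nonlinearity changes the directions in which its energy travels. If this happens at every focus, the energy no longer follows a geodesic and could avoid the damping forever.

We use the scheme by which Khanmamedov and Simsek [16] treated a noncompact nonlocal term in the plate equation. They integrate that term by parts in time, bound the resulting coefficient by an arbitrarily small constant plus a large multiple of the dissipation, and apply Gronwall's inequality, the dissipation being integrable in time. These three steps appear below in (4.6), (4.7) and Theorem 4.1. To carry them out for (1.1) we need a new rigidity result: a solution of the quintic equation in $\R^3$ whose incoming and outgoing waves have disjoint angular supports is zero. We derive this result and the unique continuation from a single lemma on analyticity.

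The paper has four more sections. Section 2 contains the setting and the main results. In Section 3 we prove the lemma on analyticity and the unique continuation. In Section 4 we prove four further lemmas, deduce the asymptotic compactness, and obtain the attractor and the decay. In Section 5 we verify our geometric condition in the cases named in the abstract.

\section{Statement of the problem and the main results}

Let $(M,g)$ be a smooth, compact, connected three-dimensional Riemannian manifold without boundary. We consider the problem
\begin{equation}
u_{tt}-\Delta u+\alpha(x)u_t+\lambda u+f(u)=h(x),\qquad (t,x)\in(0,\infty)\times M, \tag{2.1}
\end{equation}
\begin{equation}
u(0,x)=u_0(x),\quad u_t(0,x)=u_1(x),\qquad x\in M, \tag{2.2}
\end{equation}
for real $u$, where $\lambda>0$, $h\in L^2(M)$ and, for some $T_0>0$,
\begin{equation}
\alpha\in C(M),\quad \alpha\geq0,\quad \omega:=\{x\in M:\alpha(x)>0\}, \tag{2.3}
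\end{equation}
\begin{equation}
\text{every unit speed geodesic meets $\omega$ at some time in $(0,T_0)$}, \tag{2.4}
\end{equation}
\begin{equation}
f(s)=s^5+c_4s^4+\dots+c_1s+c_0,\qquad c_j\in\R. \tag{2.5}
\end{equation}

Put $\Lambda=(\lambda-\Delta)^{1/2}$ and $\vec u=(u,u_t)$, and denote the scalar product of $L^2(M)$ by $(\cdot,\cdot)$. The space $\HH=H^1(M)\times L^2(M)$ carries the norm given by $\|(u_0,u_1)\|_\HH^2=\|\Lambda u_0\|_{L^2}^2+\|u_1\|_{L^2}^2$. For a compact interval $I$, let $X(I)$ be the space of functions with $\vec u\in C(I;\HH)$ and
\[
\|u\|_{X(I)}=\|\vec u\|_{C(I;\HH)}+\|u\|_{L^4(I;L^{12})}+\|u\|_{L^5(I;L^{10})}<\infty .
\]
By a solution we always mean one that belongs to $X(I)$ on compact intervals.

If $q\in L^{5/4}(I;L^{5/2})$ and $t_0\in I$, the equation $w_{tt}+\Lambda^2w+\alpha w_t+qw=G$ has a unique solution with given $\vec w(t_0)$, and
\begin{equation}
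\|w\|_{X(I)}\leq C\big(|I|,\|q\|_{L^{5/4}(I;L^{5/2})}\big)\left(\|\vec w(t_0)\|_\HH+\|G\|_{L^1(I;L^2)}\right), \tag{2.6}
\end{equation}
with $C$ nondecreasing in both arguments. For $\alpha=q=0$ this is the Strichartz estimate [15]. The general case follows by dividing $I$ into short intervals on which the norm of $q$ is small, since $\|qw\|_{L^1L^2}\leq\|q\|_{L^{5/4}L^{5/2}}\|w\|_{L^5L^{10}}$.

The following well-posedness result is essentially contained in [17].

\begin{theorem}
Assume (2.3) and (2.5). For every $(u_0,u_1)\in\HH$, problem (2.1)-(2.2) has a unique global solution, and
\begin{equation}
\Phi(\vec u(t))+\int_s^t\!\!\int_M\alpha|u_t|^2\,dx\,d\tau=\Phi(\vec u(s)),\qquad t\geq s\geq0, \tag{2.7}
\end{equation}
where $\Phi(u_0,u_1)=\frac12\|(u_0,u_1)\|_\HH^2+\int_M(F(u_0)-hu_0)\,dx$ and $F(s)=\int_0^sf$. If $u$ and $v$ are solutions whose data have norm at most $R$, then
\begin{equation}
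\|u\|_{X([0,T])}\leq C(T,R),\qquad \|u-v\|_{X([0,T])}\leq C(T,R)\|\vec u(0)-\vec v(0)\|_\HH. \tag{2.8}
\end{equation}
\end{theorem}

\begin{proof}
The equation $\tilde u_{tt}-\Delta\tilde u+\tilde u+\tilde u^5=0$ is globally well posed, and $\|\tilde u\|_{X([0,1])}\leq A(R)$ for data of norm at most $R$. This bound is a consequence of the nonlinear profile decomposition (see [17, Section 2], and [2] for $\R^3$). We look for $u=\tilde u+r$, where $r$ has zero data and
\begin{align*}
r_{tt}+\Lambda^2r+\alpha r_t+5\tilde u^4r={}&h-\alpha\tilde u_t+(1-\lambda)\tilde u-\big[f(\tilde u+r)-(\tilde u+r)^5\big]\\
&-\big[(\tilde u+r)^5-\tilde u^5-5\tilde u^4r\big].
\end{align*}
The last bracket is at least quadratic in $r$. The other terms on the right, as maps from the unit ball of $X([0,\tau])$ to $L^1(0,\tau;L^2)$, have size and Lipschitz constant $O(\tau^{1/5})$. By (2.6), the contraction principle applies in a small ball for some $\tau=\tau(R)$. Since $f(u)\in L^1L^2$, equality (2.7) holds. It bounds $\|\vec u(t)\|_\HH$ uniformly in $t$, so the construction can be iterated. Uniqueness and the second bound in (2.8) follow from (2.6) with $q=\int_0^1f'(v+\sigma(u-v))\,d\sigma$.
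\end{proof}

Hence $S(t)(u_0,u_1)=\vec u(t)$ defines a strongly continuous semigroup in $\HH$. Our first main result is the unique continuation property. It holds for every metric.

\begin{theorem}
Assume (2.3)-(2.5) and let $T>T_0$. If $u\in X([0,T])$ solves (2.1) and $u_t=0$ in $(0,T)\times\omega$, then $u$ does not depend on $t$.
\end{theorem}

Let $S_x$ be the unit sphere of $T_xM$, with its surface measure. As in [17], we call $(x,y,s)$, with $s>0$, a \emph{focus} if $\mes\{\theta\in S_x:\exp_x(s\theta)=y\}>0$. The infimum of such $s$ is denoted by $T_{\rm foc}\in(0,\infty]$.

Let $O(x)$ be the set of $\theta\in S_x$ for which there are $\tau>0$ and an open neighbourhood $\Gamma\subset S_x$ of $\theta$ such that
\[
\exp_x(\tau\theta)\in\omega,\qquad \mes\{\theta'\in\Gamma:\exp_x(s\theta')=y\}=0\quad\forall s\in(0,\tau],\ \forall y\in M.
\]
Thus $O(x)$ is the open set of directions that reach $\omega$ before they refocus. Let $Z(x)$ be the smallest closed subset of $S_x$ outside which almost every direction belongs to $O(x)$. We shall use the condition
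\begin{equation}
Z(x)\cap(-Z(x))=\emptyset,\qquad\forall x\in M. \tag{2.9}
\end{equation}
It holds, in particular, if $O(x)\cup(-O(x))=S_x$ for all $x$.

\begin{theorem}
Assume (2.3)-(2.5) and (2.9). Then $\{S(t)\}_{t\geq0}$ has a global attractor $\mathcal A$ in $\HH$. It coincides with the unstable manifold $\mathcal M^u(\mathcal N)$ of the set $\mathcal N$ of stationary points, has finite fractal dimension, and is bounded in $H^2(M)\times H^1(M)$.

If, in addition, $h=0$ and $sf(s)\geq0$ for all $s$, then there is $\kappa>0$ such that, for every $R>0$,
\begin{equation}
\|S(t)\varphi\|_\HH\leq C_Re^{-\kappa t}\|\varphi\|_\HH,\qquad\forall t\geq0,\quad\|\varphi\|_\HH\leq R. \tag{2.10}
\end{equation}
\end{theorem}

In many cases (2.9) is no restriction at all.

\begin{theorem}
Conditions (2.3) and (2.4) imply (2.9) in each of the following cases:
\begin{enumerate}
\item[(i)] $T_0\leq2T_{\rm foc}$;
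\item[(ii)] $\alpha>0$ a.e.\ in $M$;
\item[(iii)] $(M,g)$ has no conjugate points, or is real analytic with infinite fundamental group;
\item[(iv)] $(M,g)$ is locally homogeneous, for instance the round sphere $\Sp^3$;
\item[(v)] $g$ belongs to a certain residual set of $C^\infty$ metrics on $M$, which does not depend on $\alpha$.
\end{enumerate}
\end{theorem}

\begin{remark}
Estimate (2.10) implies the exponential decay of the equation linearized at zero, which requires (2.4) for some $T_0$. So in cases (ii)-(v) the geometric control condition is necessary and sufficient for (2.10). Case (i) contains the assumption $T_0<T_{\rm foc}$ of [17], and case (ii) is the analogue of the assumption on the damping in [16]. We do not know whether (2.9) can be dropped for every metric, and we do not treat manifolds with boundary.
\end{remark}

\section{Proof of Theorem 2.2}

The idea of obtaining analyticity from a reduction to finitely many modes comes from [11], [13] and [18]. The version below asks only for compactness in a linearized problem, and for this reason it applies at the critical exponent.

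\begin{lemma}
Let $H_1,H_2$ be real Hilbert spaces and let $\varphi:(-\delta,\delta)\to H_1$ be continuous. Assume that:
\begin{enumerate}
\item[(a)] $\Psi(\varphi(s))=0$ for small $s$, where $\Psi$ is a real analytic map from a neighbourhood of $\varphi(0)$ to $H_2$, and $\Psi'(\varphi(0))$ is the sum of an operator bounded from below and a compact operator;
\item[(b)] for every $e$ in a dense subset of $H_1$ there is a real analytic $b_e:H_1\to\R$ such that $\frac{d}{ds}\langle\varphi(s),e\rangle=b_e(\varphi(s))$.
\end{enumerate}
Then $\varphi$ is real analytic near $s=0$.
\end{lemma}

\begin{proof}
The kernel of $\Psi'(\varphi(0))$ has finite dimension $m$. Choose $e_1,\dots,e_m$ from the dense subset so close to an orthonormal basis of this kernel that $P\xi=(\langle\xi,e_j\rangle)_{j=1}^m$ is injective on it. The operator
\[
(\Psi'(\varphi(0)),P):H_1\to H_2\times\R^m
\]
is injective and is a compact perturbation of an operator bounded from below. Hence it is itself bounded from below and has a bounded left inverse $B$.

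The analytic map $\Theta(\xi)=B(\Psi(\xi),P\xi)$ satisfies $\Theta'(\varphi(0))=I$, so it has a local analytic inverse. With $y(s)=P\varphi(s)$ we get, for small $s$,
\[
\varphi(s)=\Xi(y(s)),\qquad\text{where }\Xi(y)=\Theta^{-1}(B(0,y)).
\]
By (b), $y$ solves the system $y_j'=b_{e_j}(\Xi(y))$ of ordinary differential equations, whose right hand side is analytic. Therefore $y$, and with it $\varphi$, is analytic.
\end{proof}

We record two standard facts. By compactness, (2.4) remains true for an open set on which $\alpha$ has a positive lower bound. So, by [3] and [21], the solutions of $w_{tt}+\Lambda^2w=0$ satisfy
\begin{equation}
\|\vec w(0)\|_\HH^2\leq C\int_0^{T_0}\!\!\int_M\alpha|w_t|^2\,dx\,dt, \tag{3.1}
\end{equation}
and the contraction semigroup generated by $w_{tt}+\Lambda^2w+\alpha w_t=0$ is exponentially stable.

Next, fix $k_0$ with $f'+k_0\geq0$ and put $\mathcal G(v)=\Lambda^2v+f(v)+k_0v$. This operator is strongly monotone, hence injective, on $H^1(M)$. Testing the Galerkin approximations with $v$ and $-\Delta v$ shows that it maps $H^2(M)$ onto $L^2(M)$, with
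\begin{equation}
\|v\|_{H^2}\leq C(1+\|\mathcal G(v)\|_{L^2}). \tag{3.2}
\end{equation}
Its derivative $\Lambda^2+f'(v)+k_0$ is invertible, so $\mathcal G^{-1}:L^2(M)\to H^2(M)$ is real analytic.

\begin{proof}[Proof of Theorem 2.2]
Since $\alpha u_t=0$, the function $u$ solves the undamped equation. Fix $t_0\in(0,T-T_0)$ and put $\varphi(s)=\vec u(t_0+s)$.

\textbf{Step 1 (Analyticity in time).} On $[0,T_0]$, the undamped equation with data $\xi\in\HH$ reads
\[
v+\mathcal D(f(v)-h)=\mathcal W_0\xi,
\]
where $\mathcal W_0$ is the free evolution and $\mathcal D$ is the Duhamel operator of $\partial_t^2+\Lambda^2$. The left hand side is a continuous polynomial map of $X([0,T_0])$ into itself, and its derivative is invertible by (2.6) with $\alpha=0$. By the implicit function theorem, the solution $v=\mathcal W(\xi)$ is analytic in $\xi$. Define
\[
\Psi(\xi)=\sqrt\alpha\,\partial_t\mathcal W(\xi)\in L^2((0,T_0)\times M).
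\]
Then $\Psi(\varphi(s))=0$ for small $s$.

The function $w=\mathcal W'(\varphi(0))\xi$ satisfies $w=\mathcal W_0\xi-\mathcal D(qw)$ with $q=f'(u(t_0+\cdot))$. The map $\xi\mapsto qw$ is compact from $\HH$ to $L^1(0,T_0;L^2)$. Indeed, $\xi\mapsto w$ is bounded into $L^5L^{10}$ and compact into $L^1L^2$, and $q$ is a limit of bounded functions in $L^{5/4}L^{5/2}$. Together with (3.1), this gives condition (a) of Lemma 3.1.

Condition (b) holds for smooth $e=(e_0,e_1)$, with the continuous polynomial
\[
b_e(\xi_0,\xi_1)=(\xi_1,\Lambda^2e_0)-(\xi_0,\Lambda^2e_1)-(f(\xi_0)-h,e_1).
\]
Thus $u$ is analytic near $t_0$ with values in $H^1(M)$. Since $u=\mathcal G^{-1}(h+k_0u-u_{tt})$, it is also analytic with values in $H^2(M)\subset L^\infty(M)$.

\textbf{Step 2 (Imaginary time).} Extend $u$ holomorphically to a complex disc around $t_0$. The equation and the identity $u_t|_\omega=0$ persist in this disc. We pass to imaginary time, a device used in [18] to obtain analyticity in space. For small $\delta$, the function $w(s,x)=u_t(t_0+is,x)$ belongs to $H^2((-\delta,\delta)\times M)$, vanishes in $(-\delta,\delta)\times\omega$, and solves
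\[
w_{ss}+\Delta w=\big(\lambda+f'(u(t_0+is,x))\big)w.
\]
This is an elliptic equation with a bounded potential on a connected manifold. By Aronszajn's theorem [1], a solution that vanishes on a nonempty open set vanishes identically. Hence $u_t=0$ in the disc, so $u(t_0)$ is a stationary solution. By uniqueness, $u\equiv u(t_0)$.
\end{proof}

\section{Proof of Theorem 2.3}

We begin with the equation that describes a concentrating solution:
\begin{equation}
U_{ss}-\Delta U+U^5=0\quad\text{in }\R\times\R^3. \tag{4.1}
\end{equation}
We consider real solutions with $(U,U_s)\in L^\infty(\R;\dot H^1\times L^2)$ and $U\in L^5(\R;L^{10})$. We regard $L^2(\R^3;\mathbb C)$ as a real Hilbert space with scalar product $\langle\cdot,\cdot\rangle$, and put $z=|D|U+iU_s$. Then $z_s=-i|D|z-iU^5$. Since $U^5\in L^1(\R;L^2)$, the limits
\[
z_\pm=\lim_{s\to\pm\infty}e^{is|D|}z(s)
\]
exist in $L^2$, and
\begin{equation}
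\begin{gathered}
U(s)=\re|D|^{-1}e^{-is|D|}\Big(z_--i\int_{-\infty}^se^{i\sigma|D|}U^5(\sigma)\,d\sigma\Big),\\
z_+=z_--i\int_\R e^{i\sigma|D|}U^5(\sigma)\,d\sigma .
\end{gathered}\tag{4.2}
\end{equation}
We say that $\psi\in L^2$ is \emph{directed in} $A\subset\Sp^2$ if $\hat\psi(\xi)=0$ for almost every $\xi$ with $\xi/|\xi|\notin A$.

\begin{lemma}
Let $U$ be such a solution of (4.1). If $z_-$ and $z_+$ are directed in disjoint closed sets $A_-$ and $A_+$, then $U=0$.
\end{lemma}

\begin{proof}
The Strichartz estimates in $\R^3$ are global in time. So the analogue of (2.6) for $\partial_s^2-\Delta+q$ holds on $I=\R$, with data prescribed at $-\infty$ or at $+\infty$. In particular, each of $z_-$ and $z_+$ determines $U$. Suppose that $U\neq0$. Then $z_\pm\neq0$, so $A_+\neq\emptyset$ and $A_-\neq\Sp^2$.

Apply the implicit function theorem in $L^5(\R;L^{10})$ to the first equation in (4.2). It shows that the scattering map $\Sigma$, which sends the incoming state to the outgoing one, is defined and real analytic near $z_-$. Moreover,
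\[
\Sigma'(z_-)\psi-\psi=-5i\int_\R e^{i\sigma|D|}U^4W\,d\sigma,
\]
where $W$ solves the linearized equation with incoming state $\psi$, and
\[
\|W\|_{L^5L^{10}}+\|\nabla_{s,y}W\|_{L^\infty L^2}\leq C\|\psi\|_{L^2}.
\]
The map $\psi\mapsto W$ is compact into $L^2_{\rm loc}(\R^4)$, and $U^4$ is a limit of $C_c^\infty$ functions in $L^{5/4}L^{5/2}$. Hence $\Sigma'(z_-)-I$ is compact.

Choose $\chi\in C(\Sp^2)$ equal to $1$ near $A_-$ and to $0$ near $A_+$, and let $\chi(D)$ be the Fourier multiplier with symbol $\chi(\xi/|\xi|)$. Put
\[
\Psi(\psi)=(1-\chi(D))\psi+\chi(D)\Sigma(\psi).
\]
Then $\Psi'(z_-)-I$ is compact. Let $\{R_s\}$ be a one-parameter group of rotations and $\varphi(s)=z_-\circ R_s$. Equation (4.1) is invariant under rotations, so $\Sigma(\varphi(s))=z_+\circ R_s$. By the choice of $\chi$, we have $\Psi(\varphi(s))=0$ for small $s$. Condition (b) of Lemma 3.1 holds for Schwartz functions $e$, with $b_e(\psi)=-\langle\psi,Ye\rangle$, where $Y$ is the vector field generating $R_s$. Therefore $\varphi$ is analytic near $0$ and, by the group property, on $\R$.

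Now take a closed spherical cap $A_0$, with nonempty interior, disjoint from $A_-$. If $e$ is directed in $A_0$, then $\langle z_-\circ R_s,e\rangle=0$ for small $s$, and hence for all $s$. Every rotation lies in a one-parameter group, so $\hat z_-$ vanishes a.e.\ in the cone over every rotated copy of $A_0$. Finitely many such copies cover $\Sp^2$. Thus $z_-=0$, a contradiction.
\end{proof}

Next we construct test functions. They are linear concentrating waves of the type studied in [12] and [17]. Fix $x_0\in M$ and a chart in which $x_0=0$ and $g_{jk}(0)=\delta_{jk}$, so that $S_{x_0}=\Sp^2$. Let $\eta$ be a smooth cut-off function supported in the chart and equal to $1$ near $0$. Given $x_n\to0$ and $\varepsilon_n\to0^+$, define
\[
J_n\phi(x)=\varepsilon_n^{-3/2}\eta(x)\phi\Big(\frac{x-x_n}{\varepsilon_n}\Big).
\]
For $k=0,1,2$, the operators $\varepsilon_n^kJ_n:H^k(\R^3)\to H^k(M)$ are uniformly bounded.

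Let $\theta\in O(x_0)$, with $\tau$ and $\Gamma$ as in the definition of $O(x_0)$. After shrinking $\Gamma$, we find $\delta\in(0,\tau)$ and a compact set $K\subset\omega$ such that $\exp_{x_0}(t\Gamma)\subset K$ for $t\in[\tau-\delta,\tau]$. Let $\hat\psi\in C_c^\infty(\{\xi\neq0:\xi/|\xi|\in\Gamma\})$ and put
\begin{equation}
\zeta_n(t)=e^{-it\Lambda}J_n\psi,\qquad v_n=\re\Lambda^{-1}\zeta_n,\qquad V(s)=\re|D|^{-1}e^{-is|D|}\psi. \tag{4.3}
\end{equation}
Then $v_n$ is a smooth solution of $v_{tt}+\Lambda^2v=0$ with uniformly bounded energy, and $v_{nt}=\im\zeta_n$. Since $J_n\psi\rightharpoonup0$ in $L^2(M)$, we also have
\begin{equation}
\sup_t\|\Lambda^{-1}\zeta_n(t)\|_{L^2}\to0. \tag{4.4}
\end{equation}

\begin{lemma}
The functions (4.3) have the following properties:
\begin{enumerate}
\item[(i)] $\vec v_n(\varepsilon_ns)-(\varepsilon_nJ_nV(s),J_nV_s(s))\to0$ in $\HH$, for every $s\in\R$;
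\item[(ii)] $b\,v_{nt}(t)\to0$ in $L^2(M)$, if $t\in[\tau-\delta,\tau]$ and $b\in C^\infty(M)$ vanishes on $K$;
\item[(iii)] $\displaystyle\lim_{s\to\infty}\limsup_{n\to\infty}\sup_{\varepsilon_ns\leq t\leq\tau}\|v_n(t)\|_{L^6}=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\varepsilon_n^2\Lambda^2J_n\phi+J_n\Delta\phi\to0$ in $L^2(M)$ for $\phi\in C_c^\infty(\R^3)$, and by density for $\phi\in H^2(\R^3)$. It follows that
\begin{equation}
m(\varepsilon_n\Lambda)J_n\phi-J_nm(|D|)\phi\to0\quad\text{in }L^2(M) \tag{4.5}
\end{equation}
for all $\phi\in L^2(\R^3)$ when $m(r)=(1+r^2)^{-1}$. The continuous functions $m$ on $[0,\infty)$ that vanish at infinity and have this property form a closed algebra. By the Stone--Weierstrass theorem, all continuous functions vanishing at infinity belong to it. Factoring out $1+r^2$, we also get (4.5) for $\phi\in H^2(\R^3)$ and continuous $m$ with $|m(r)|\leq C(1+r)$. The choices $m(r)=e^{-isr}$ and $m(r)=r$ give
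\[
\zeta_n(\varepsilon_ns)=J_n\big(|D|V(s)+iV_s(s)\big)+o(1)=\Lambda\big(\varepsilon_nJ_nV(s)\big)+iJ_nV_s(s)+o(1),
\]
which is (i).

If $A$ is a classical pseudodifferential operator of order zero with principal symbol $a$, then (see [9])
\[
(AJ_n\psi,J_n\psi)\to(2\pi)^{-3}\int a(x_0,\xi)|\hat\psi(\xi)|^2d\xi .
\]
By Egorov's theorem, $e^{it\Lambda}Ae^{-it\Lambda}$ is again such an operator, and its principal symbol is $a$ composed with the geodesic flow. It is Lipschitz in $t$ in the operator norm, because $[\Lambda,A]$ is bounded. We apply this with $A=b$ and $A=-\Lambda^{-1}\operatorname{div}(b\nabla\Lambda^{-1}\cdot)$, where $b\in C^\infty(M)$. We find that, if $t_n\to t$, then both $|\zeta_n(t_n)|^2dx$ and $|\nabla\Lambda^{-1}\zeta_n(t_n)|^2dx$ converge weakly to the image $\nu_t$ of $(2\pi)^{-3}|\hat\psi|^2d\xi$ under the map $\xi\mapsto\exp_{x_0}(t\xi/|\xi|)$. For $t\in[\tau-\delta,\tau]$ this measure is supported in $K$, which proves (ii).

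For (iii), it is enough to show that $\|\Lambda^{-1}\zeta_n(t_n)\|_{L^6}\to0$ along any subsequence with $t_n\to t\in[0,\tau]$ and $t_n/\varepsilon_n\to\infty$. Let first $t>0$. By the choice of $\Gamma$, the measure $\nu_t$ has no atoms. By Lions' lemma [20, Lemma I.1], a sequence that tends weakly to zero in $H^1$, and whose squared gradients converge to a measure without atoms, tends to zero in $L^6$. In view of (4.4), this settles the case $t>0$.

If $t=0$, we use the standard short time dispersive estimate (see [15], [22])
\[
\|\beta(\varepsilon\Lambda)e^{-it\Lambda}\|_{L^1\to L^\infty}\leq C_\beta\varepsilon^{-3}(1+|t|/\varepsilon)^{-1},\qquad\beta\in C_c^\infty(0,\infty),\quad|t|\leq t_M .
\]
Take $\beta$ with $\beta(|D|)\psi=\psi$. By (4.5) and the Sobolev inequality, we may replace $\Lambda^{-1}\zeta_n(t_n)$ by $w_n=\Lambda^{-1}\beta(\varepsilon_n\Lambda)\zeta_n(t_n)$. Since $\|J_n\psi\|_{L^1}\leq C\varepsilon_n^{3/2}$, the dispersive estimate for $\beta(r)/r$ and the spectral theorem give
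\[
\|w_n\|_{L^\infty}\leq C\varepsilon_n^{-1/2}(1+t_n/\varepsilon_n)^{-1},\qquad\|w_n\|_{L^2}\leq C\varepsilon_n .
\]
Therefore $\|w_n\|_{L^6}\leq C(1+t_n/\varepsilon_n)^{-2/3}\to0$.
\end{proof}

We can now show that solutions which dissipate little energy do not concentrate.

\begin{lemma}
Assume (2.3), (2.5) and (2.9). Let $L_n\to\infty$ and let $u_n$ be solutions of (2.1) on $[-L_n,L_n]$ such that
\[
\sup_n\sup_{|t|\leq L_n}\|\vec u_n(t)\|_\HH<\infty,\qquad D_n:=\int_{-L_n}^{L_n}\!\int_M\alpha|u_{nt}|^2\,dx\,dt\to0 .
\]
Then $\{u_n(0)\}$ is relatively compact in $L^6(M)$.
\end{lemma}

\begin{proof}
We argue by contradiction and pass to subsequences freely. By (2.8), $u_n$ is bounded in $X(I)$ for every compact $I$.

\textbf{Step 1 (The limit profile).} We may assume that $u_n(0)\rightharpoonup u_*$ in $H^1(M)$, and that $w_n=\eta_0(u_n(0)-u_*)$ stays away from zero in $L^6$ for some cut-off function $\eta_0$ supported in a chart. The sequence $w_n$ is bounded in $\dot H^1(\R^3)$. By G\'erard's description of the defect of compactness of $\dot H^1\subset L^6$ (see [10]), there are $x_n$ and $\varepsilon_n>0$ such that $\varepsilon_n^{1/2}w_n(x_n+\varepsilon_n\cdot)$ has a nonzero weak limit. Since $w_n\to0$ in $L^2$, we have $\varepsilon_n\to0$, and we may assume that $x_n\to x_0\in\operatorname{supp}\eta_0$. After an affine change of the chart, $x_0=0$ and $g_{jk}(0)=\delta_{jk}$. Put
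\[
U_n(s,y)=\varepsilon_n^{1/2}u_n(\varepsilon_ns,x_n+\varepsilon_ny).
\]
The rescalings of the fixed function $u_*$ tend weakly to zero, so $U_n(0)$ has a nonzero weak limit in $L^6_{\rm loc}$.

By scale invariance, on the sets $\{|s|,|y|\leq c/\varepsilon_n\}$ the functions $U_n$ are uniformly bounded in $L^\infty L^6\cap L^5L^{10}$, and $\nabla_{s,y}U_n$ are uniformly bounded in $L^\infty L^2$. With $g_n(y)=g(x_n+\varepsilon_ny)$, we have
\[
U_{nss}-\Delta_{g_n}U_n+U_n^5=\varepsilon_n^{5/2}h-\varepsilon_n\alpha U_{ns}-\varepsilon_n^2\lambda U_n-\sum_{j=0}^4c_j\varepsilon_n^{(5-j)/2}U_n^j,
\]
where $h$ and $\alpha$ are evaluated at $x_n+\varepsilon_ny$. The right hand side tends to zero in $L^\infty L^{6/5}_{\rm loc}$, and $U_{nss}$ is bounded in $L^\infty H^{-1}_{\rm loc}$. By the Arzel\`a--Ascoli theorem, $U_n\to U$ in $C_{\rm loc}(\R;L^5_{\rm loc})$, and $\nabla_{s,y}U_n(s)\rightharpoonup\nabla_{s,y}U(s)$ in $L^2_{\rm loc}$ for every $s$. The limit $U$ is a solution of (4.1) in the class considered above, and $U(0)\neq0$. Let $z$ and $z_\pm$ be associated with $U$.

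\textbf{Step 2 (An almost conserved quantity).} Take $\theta\in O(x_0)$ and $\psi$, $v_n$, $V$ as in (4.3), and put
\[
p_n(t)=(\Lambda u_n(t),\Lambda v_n(t))+(u_{nt}(t),v_{nt}(t)).
\]
By Lemma 4.2(i) and Step 1, for every $s$,
\[
\lim_{n\to\infty}p_n(\varepsilon_ns)=\int_{\R^3}\big(\nabla U\cdot\nabla V+U_sV_s\big)(s,y)\,dy=\langle e^{is|D|}z(s),\psi\rangle .
\]
The last expression tends to $\langle z_+,\psi\rangle$ as $s\to\infty$.

By (2.1), $p_n'=-(\alpha u_{nt}+f(u_n)-h,v_{nt})$. The function $v_{nt}$ is not small, but $v_n$ is. We therefore integrate by parts in time:
\begin{equation}
\begin{aligned}
p_n(t)-p_n(\varepsilon_ns)={}&-\int_{\varepsilon_ns}^t(\alpha u_{nt},v_{nt})\,dt'-(f(u_n)-h,v_n)\Big|_{\varepsilon_ns}^t\\
&+\int_{\varepsilon_ns}^t(f'(u_n)u_{nt},v_n)\,dt'.
\end{aligned}\tag{4.6}
\end{equation}
On $[0,\tau]$, the functions $f(u_n)-h$ are bounded in $L^\infty L^{6/5}$, and
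\[
\|f'(u_n)u_{nt}\|_{L^1L^{6/5}}\leq C\big(1+\|u_n\|_{L^4L^{12}}^4\big)\|u_{nt}\|_{L^\infty L^2}\leq C.
\]
Hence, for $s>0$ and $t\in[\varepsilon_ns,\tau]$,
\[
|p_n(t)-p_n(\varepsilon_ns)|\leq CD_n^{1/2}+C\sup_{\varepsilon_ns\leq t'\leq\tau}\|v_n(t')\|_{L^6}.
\]
Letting first $n\to\infty$ and then $s\to\infty$, we conclude from Lemma 4.2(iii) that $p_n(t)\to\langle z_+,\psi\rangle$ uniformly on $[\tau-\delta,\tau]$.

\textbf{Step 3 (The effect of the damping).} Let $\rho\in C_c^\infty(\tau-\delta,\tau)$ with $\int\rho\,dt=1$. Since $\Lambda^2v_n=-v_{ntt}$, we have
\[
\int\rho p_n\,dt=2\int\rho\,(u_{nt},v_{nt})\,dt+\int\rho'(u_n,v_{nt})\,dt .
\]
The last integral tends to zero by (4.4). Choose $b\in C^\infty(M)$ with $b=0$ on $K$ and $\operatorname{supp}(1-b)\subset\omega$. Then
\[
\Big|\int\rho\,(u_{nt},v_{nt})\,dt\Big|\leq CD_n^{1/2}+C\int_{\tau-\delta}^\tau\|b\,v_{nt}\|_{L^2}\,dt\to0,
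\]
by Lemma 4.2(ii) and dominated convergence. Thus $\langle z_+,\psi\rangle=0$. Since $\theta$ and $\psi$ are arbitrary, $\hat z_+$ vanishes a.e.\ in the cone over $O(x_0)$. Hence $z_+$ is directed in $Z(x_0)$.

The sign of the damping term played no role in Steps 2 and 3, so they also apply to $u_n(-t)$. The corresponding profile is $U(-s)$, and its outgoing state is $\overline{z_-}$. Hence $\overline{z_-}$ is directed in $Z(x_0)$, that is, $z_-$ is directed in $-Z(x_0)$. By (2.9) and Lemma 4.1, $U=0$. This contradicts Step 1.
\end{proof}

Let $\mathcal N_0$ be the set of $\phi\in H^1(M)$ with $\Lambda^2\phi+f(\phi)=h$, so that $\mathcal N=\mathcal N_0\times\{0\}$. It contains a minimizer of $\Phi(\cdot,0)$. It is bounded in $H^1(M)$, because $sf(s)\geq-C$. By (3.2), it is bounded in $H^2(M)$, and so it is compact in $L^\infty(M)$.

The next lemma plays the role of [16, Lemma 3.2].

\begin{lemma}
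Assume (2.3)-(2.5) and (2.9), and let $R,T>0$. For every $\gamma>0$ there exist $L\geq T$ and $c_\gamma>0$ such that
\begin{equation}
\min_{\phi\in\mathcal N_0}\|u-\phi\|_{L^5(0,T;L^{10})}\leq\gamma+c_\gamma\int_{-L}^L\!\int_M\alpha|u_t|^2\,dx\,dt \tag{4.7}
\end{equation}
for every solution $u$ of (2.1) on $[-L,L]$ with $\sup_{|t|\leq L}\|\vec u(t)\|_\HH\leq R$.
\end{lemma}

\begin{proof}
Otherwise, for some $\gamma>0$ and every integer $n\geq T$, there is a solution $u_n$ that violates (4.7) with $L=c_\gamma=n$. The left hand side is bounded by (2.8), so the dissipation of $u_n$ on $[-n,n]$ tends to zero. Along a subsequence, $u_n\to u$ in $C_{\rm loc}(\R;L^2(M))$.

For every bounded sequence $t_n$, Lemma 4.3 applies to $u_n(t_n+\cdot)$ and shows that $\{u_n(t_n)\}$ is relatively compact in $L^6(M)$. Hence $u_n(t_n)\to u(t)$ in $L^6(M)$ whenever $t_n\to t$, which means that $u_n\to u$ in $C_{\rm loc}(\R;L^6(M))$. From (2.8) and the inequality
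\[
\|w\|_{L^5L^{10}}\leq\|w\|_{L^\infty L^6}^{1/5}\|w\|_{L^4L^{12}}^{4/5},
\]
we get $u_n\to u$ in $L^5_{\rm loc}(\R;L^{10})$.

Thus $f(u_n)\to f(u)$ in $L^1_{\rm loc}(\R;L^2)$, and $u$ is a solution of (2.1) on $\R$ with $u_t=0$ in $\R\times\omega$. By Theorem 2.2, $u\in\mathcal N_0$. So the left hand side of (4.7) for $u_n$ tends to zero, although it exceeds $\gamma$.
\end{proof}

We now turn to the asymptotic compactness of the semigroup.

\begin{theorem}
Assume (2.3)-(2.5) and (2.9). There is $\kappa>0$ such that, for every bounded set $B\subset\HH$ and any solutions $u,v$ with data in $B$,
\begin{equation}
\|\vec u(t)-\vec v(t)\|_\HH\leq C_Be^{-\kappa t}\|\vec u(0)-\vec v(0)\|_\HH+C_B\sup_{0\leq s\leq t}\|u(s)-v(s)\|_{L^2},\quad t\geq0. \tag{4.8}
\end{equation}
Consequently, if $\varphi_m\in B$ and $t_m\to\infty$, then $\{S(t_m)\varphi_m\}$ is relatively compact in $\HH$.
\end{theorem}

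\begin{proof}
By (2.7), there is $R=R(B)$ such that every solution with data in $B$ satisfies
\begin{equation}
\sup_{t\geq0}\|\vec u(t)\|_\HH\leq R,\qquad\int_0^\infty\!\!\int_M\alpha|u_t|^2\,dx\,dt\leq R. \tag{4.9}
\end{equation}
Fix $T$ such that the linear damped semigroup has norm at most $1/4$ at time $T$. Put $w=u-v$, $I_k=[kT,(k+1)T]$, and
\[
y_k=\|\vec w(kT)\|_\HH,\qquad d_k(u)=\min_{\phi\in\mathcal N_0}\|u-\phi\|_{L^5(I_k;L^{10})}.
\]
We have $f(u)-f(v)=Q(u,v)w$, where $Q$ is a polynomial of degree four. Let $\phi_1$ and $\phi_2$ realize $d_k(u)$ and $d_k(v)$. Then $\|Q(\phi_1,\phi_2)\|_{L^\infty}\leq C$ and, by (2.8) and (4.9),
\[
\|Q(u,v)-Q(\phi_1,\phi_2)\|_{L^{5/4}(I_k;L^{5/2})}\leq C(d_k(u)+d_k(v)),\qquad\|w\|_{X(I_k)}\leq Cy_k .
\]
Duhamel's formula therefore gives
\[
y_{k+1}\leq\Big(\frac14+C_1\big(d_k(u)+d_k(v)\big)\Big)y_k+C_1\sup_{t\in I_k}\|w(t)\|_{L^2},
\]
where $C_1$ depends only on $B$. Applying Lemma 4.4 with $\gamma=1/(8C_1)$, we obtain
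\[
y_{k+1}\leq\frac12(1+a_k)y_k+C_1\sup_{t\in I_k}\|w(t)\|_{L^2}.
\]
Here $a_k$ is a constant depending only on $B$ if $kT<L$, and
\[
a_k=2C_1c_\gamma\int_{kT-L}^{kT+L}\!\int_M\alpha\big(|u_t|^2+|v_t|^2\big)\,dx\,dt\qquad\text{if }kT\geq L .
\]
By (4.9), $\sum_ka_k\leq C_2$, where $C_2$ depends only on $B$. The discrete Gronwall inequality yields
\[
y_k\leq e^{C_2}\Big(2^{-k}y_0+2C_1\sup_{0\leq t\leq kT}\|w(t)\|_{L^2}\Big).
\]
Together with (2.8), this proves (4.8) with $\kappa=T^{-1}\ln2$.

Now let $\vec u_m(t)=S(t)\varphi_m$. By (4.9) and the Arzel\`a--Ascoli theorem, there is a subsequence along which $u_m(t_m+\cdot)$ converges in $C([-j,0];L^2(M))$ for every $j\in\mathbb N$. We apply (4.8) to the bounded set $\bigcup_{t\geq0}S(t)B$ and get, along this subsequence,
\[
\limsup_{m,l\to\infty}\|S(t_m)\varphi_m-S(t_l)\varphi_l\|_\HH\leq Ce^{-\kappa j},\qquad\forall j\in\mathbb N .
\]
Hence the subsequence converges in $\HH$.
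\end{proof}

\begin{proof}[Completion of the proof of Theorem 2.3]
By (2.7) and Theorem 2.2, $\Phi$ is a strict Lyapunov function. It is bounded on bounded sets and has bounded sublevel sets. The set $\mathcal N$ is bounded, and the semigroup is asymptotically compact by Theorem 4.1. Under these hypotheses, [6, Corollary 7.5.7] provides a global attractor $\mathcal A=\mathcal M^u(\mathcal N)$. Estimates (2.8) and (4.8) say that the semigroup is quasi-stable on $\mathcal A$, with the $L^2$ norm as the compact seminorm. So $\mathcal A$ has finite fractal dimension, by [6, Theorem 7.9.6].

Let $\vec u$ be a complete trajectory in $\mathcal A$. We apply (4.8) to $u$ and $u(\cdot+\sigma)$ and let the initial time tend to $-\infty$. This gives
\[
\|\vec u(t+\sigma)-\vec u(t)\|_\HH\leq C\sup_{s\in\R}\|u(s+\sigma)-u(s)\|_{L^2}\leq C|\sigma| .
\]
Thus $(u_t,u_{tt})$ is bounded in $L^\infty(\R;\HH)$. By (3.2), $\vec u(t)$ is bounded in $H^2(M)\times H^1(M)$ for almost every $t$, and by weak lower semicontinuity for every $t$. The bound does not depend on the trajectory.

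Finally, let $h=0$ and $sf(s)\geq0$. Then $\mathcal N=\{0\}$, and $\Phi>\Phi(0)$ away from the origin, so $\mathcal A=\{0\}$. We have $f(0)=0$ and $f'(0)\geq0$. After adding $f'(0)$ to $\lambda$, we may assume that $f'(0)=0$. Take $T$ as in the proof of Theorem 4.1. By Duhamel's formula and (2.8) with $v=0$, there is $\delta_0>0$ such that
\[
\|S(T)\varphi\|_\HH\leq\tfrac14\|\varphi\|_\HH+C\|\varphi\|_\HH^2\leq\tfrac12\|\varphi\|_\HH\qquad\text{if }\|\varphi\|_\HH\leq\delta_0 .
\]
Since $\mathcal A=\{0\}$, the ball of radius $R$ is mapped into the ball of radius $\delta_0$ at some time $t_R$. Up to that time, $\|S(t)\varphi\|_\HH\leq C_R\|\varphi\|_\HH$ by (2.8). Iterating the last displayed inequality from $t_R$ on, we obtain (2.10).
\end{proof}

\section{Proof of Theorem 2.4}

(i) Let $\theta\in S_x$. By (2.4) and the openness of $\omega$, we have $\exp_x(s\theta)\in\omega$ for some $s$ with $0<|s|<T_0/2\leq T_{\rm foc}$. So $\theta$ or $-\theta$ belongs to $O(x)$, and (2.9) follows. In particular, (2.9) holds when there are no foci.

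(ii) By Fubini's theorem in polar coordinates, for almost every $\theta\in S_x$ the point $\exp_x(\tau\theta)$ lies in $\omega$ for some $\tau$ smaller than the injectivity radius. Hence $Z(x)=\emptyset$.

(iii) If there are no conjugate points, the maps $\theta\mapsto\exp_x(s\theta)$ are immersions, so there are no foci. Now let the universal cover $\widetilde M$ be real analytic, let $(x,y,s)$ be a focus, and let $\tilde x$ be a lift of $x$. The point $y$ has countably many lifts, so the map $\theta\mapsto\exp_{\tilde x}(s\theta)$ is constant on a set of positive measure. By analyticity,
\begin{equation}
\theta\mapsto\exp_{\tilde x}(s\theta)\quad\text{is constant on }S_{\tilde x}. \tag{5.1}
\end{equation}
Then no geodesic from $\tilde x$ minimizes beyond time $s$, so $\widetilde M$ is compact and the fundamental group is finite. Thus there are no foci if this group is infinite.

(iv) By Singer's theorem, $\widetilde M$ is homogeneous, and therefore real analytic. By (i), we may assume that $T_{\rm foc}<\infty$. If $(x,y,s)$ is a focus, then (5.1) holds at one point of $\widetilde M$, and by homogeneity at all points. By continuity, the same is true for $s=T_{\rm foc}$. Hence every unit speed geodesic $c$ satisfies $c(t+T_{\rm foc})=c(t-T_{\rm foc})$ for all $t$. All geodesics thus have period $2T_{\rm foc}$, so (2.4) holds with $T_0=2T_{\rm foc}$, and (i) applies.

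(v) For $N\in\mathbb N$, consider the maps
\begin{equation}
S_x\ni\theta\mapsto\exp_x(s\theta),\qquad x\in M,\quad s\in[1/N,N]. \tag{5.2}
\end{equation}
Let $\mathcal U_N$ be the set of metrics for which none of these maps is constant. Let $\mathcal V_N$ be the set of metrics for which each of them has, at every $\theta$, a nonzero derivative of some positive order. By compactness, both sets are open in the $C^\infty$ topology.

Suppose that one of the maps (5.2) is identically equal to $y$. The velocity at time $s$ then defines a continuous injection $S_x\to S_y$, which is onto by invariance of domain. Reversing the geodesics, we see that every geodesic from $y$ reaches $x$ at time $s$. Hence all geodesics from $x$ return to $x$. On the other hand, Sogge and Zelditch [23, Theorem 1.4 and Section 6] proved that, for a residual set of metrics, the initial directions of the geodesic loops at $x$ form a null set for every $x\in M$. Therefore $\mathcal U_N$ is dense.

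Real analytic metrics are dense, and those in $\mathcal U_N$ belong to $\mathcal V_N$. So $\mathcal V_N$ is open and dense, and $\bigcap_N\mathcal V_N$ is residual. All derivatives of positive order of a smooth map vanish almost everywhere on each of its level sets. Hence the metrics in $\bigcap_N\mathcal V_N$ have no foci, and (i) applies. \qed

\begin{thebibliography}{99}

\bibitem{1} N. Aronszajn, A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order, J. Math. Pures Appl. 36 (1957), 235--249.

\bibitem{2} H. Bahouri, P. G\'erard, High frequency approximation of solutions to critical nonlinear wave equations, Amer. J. Math. 121 (1999), 131--175.

\bibitem{3} C. Bardos, G. Lebeau, J. Rauch, Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary, SIAM J. Control Optim. 30 (1992), 1024--1065.

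\bibitem{4} M. M. Cavalcanti, V. N. Domingos Cavalcanti, The quintic wave equation with Kelvin--Voigt damping: Strichartz estimates, well-posedness and global stabilization, arXiv:2603.02009.

\bibitem{5} M. M. Cavalcanti, V. N. Domingos Cavalcanti, A. Vicente, Exponential decay for the quintic wave equation with locally distributed damping, Math. Ann. (2024).

\bibitem{6} I. Chueshov, I. Lasiecka, Von Karman Evolution Equations, Springer, New York, 2010.

\bibitem{7} B. Dehman, P. G\'erard, Stabilization for the nonlinear Klein--Gordon equation with critical exponent, preprint, Universit\'e Paris-Sud, 2002.

\bibitem{8} B. Dehman, G. Lebeau, E. Zuazua, Stabilization and control for the subcritical semilinear wave equation, Ann. Sci. \'Ecole Norm. Sup. 36 (2003), 525--551.

\bibitem{9} P. G\'erard, Microlocal defect measures, Comm. Partial Differential Equations 16 (1991), 1761--1794.

\bibitem{10} P. G\'erard, Description du d\'efaut de compacit\'e de l'injection de Sobolev, ESAIM Control Optim. Calc. Var. 3 (1998), 213--233.

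\bibitem{11} J. K. Hale, G. Raugel, Regularity, determining modes and Galerkin methods, J. Math. Pures Appl. 82 (2003), 1075--1136.

\bibitem{12} S. Ibrahim, Geometric-optics for nonlinear concentrating waves in focusing and non-focusing two geometries, Commun. Contemp. Math. 6 (2004), 1--23.

\bibitem{13} R. Joly, C. Laurent, Stabilization for the semilinear wave equation with geometric control condition, Anal. PDE 6 (2013), 1089--1119.

\bibitem{14} V. Kalantarov, A. Savostianov, S. Zelik, Attractors for damped quintic wave equations in bounded domains, Ann. Henri Poincar\'e 17 (2016), 2555--2584.

\bibitem{15} L. V. Kapitanski, Some generalizations of the Strichartz--Brenner inequality, Leningrad Math. J. 1 (1990), 693--726.

\bibitem{16} A. Khanmamedov, S. Simsek, Existence of the global attractor for the plate equation with nonlocal nonlinearity in $\R^n$, arXiv preprint, 2015.

\bibitem{17} C. Laurent, On stabilization and control for the critical Klein--Gordon equation on a 3-D compact manifold, J. Funct. Anal. 260 (2011), 1304--1368.

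\bibitem{18} C. Laurent, C. Loyola, Global propagation of analyticity and unique continuation for semilinear waves, arXiv:2407.02866.

\bibitem{19} C. Laurent, C. Loyola, Global propagation of analyticity and unique continuation for semilinear conservative PDEs, arXiv:2602.11240.

\bibitem{20} P.-L. Lions, The concentration-compactness principle in the calculus of variations. The limit case, Part 1, Rev. Mat. Iberoamericana 1 (1985), 145--201.

\bibitem{21} J. Rauch, M. Taylor, Exponential decay of solutions to hyperbolic equations in bounded domains, Indiana Univ. Math. J. 24 (1974), 79--86.

\bibitem{22} C. D. Sogge, Fourier Integrals in Classical Analysis, Cambridge University Press, Cambridge, 1993.

\bibitem{23} C. D. Sogge, S. Zelditch, Riemannian manifolds with maximal eigenfunction growth, Duke Math. J. 114 (2002), 387--437.

\end{thebibliography}

\end{document}
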